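\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\PP}{\mathbb P}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}

\title{\bf On K\"ahler metrics with pinched positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The motivation}

The Ricci pinching problem asks which closed manifolds carry metrics whose Ricci curvature is arbitrarily close to a constant, and whether they must carry an Einstein metric. Anderson \cite{An} showed that they must if the injectivity radius is bounded below and the diameter is bounded above. We solve the K\"ahler case of this problem for a positive constant, with no additional hypothesis.

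The manifolds in question are Fano, and lower bounds for their Ricci curvature are well understood. Following Sz\'ekelyhidi \cite{Sz}, put
\[
R(X)=\sup\{t:\ \Ric(\om)>t\om\ \text{ for some K\"ahler metric }\om\in 2\pi c_1(X)\}.
\]
C.~Li \cite{Li} proved that $R(X)=1$ if and only if $X$ is K-semistable, and that this is equivalent to a lower bound for the $K$-energy. In this case Bando \cite{Ba} found metrics whose \emph{scalar} curvature is uniformly close to a constant. The almost K\"ahler-Einstein metrics of Tian-Wang \cite{TW} have an almost optimal lower Ricci bound, and their traceless Ricci curvature is small in $L^1$. See \cite{TKZ} for a recent account.

These results do not bound the Ricci curvature from above. On Aubin's path $\Ric(\om_t)=t\om_t+(1-t)\alpha$, the metrics $\om_t$ may degenerate relative to the fixed form $\alpha$. Along the K\"ahler-Ricci flow, Tian-Zhang \cite{TZ} obtained an $L^4$ bound. If $X$ degenerates to a smooth K\"ahler-Einstein manifold, as in Tian's example \cite{Ti97}, pinched metrics can be transplanted from the limit. When the limit is singular, their existence was, as far as we know, an open question. We treat the pinching problem in Subsection 1.2, and two-sided bounds on arbitrary Fano manifolds in Subsection 1.3.

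\subsection{Ricci pinching and K-semistability}

\begin{theo}\label{main1}
For every $n$ there is $\ep_n>0$ such that the following are equivalent for a compact connected complex manifold $X$ of dimension $n$.
\begin{enumerate}
\item $X$ is a K-semistable Fano manifold.
\item For every $\ep>0$ there is a K\"ahler metric $\om\in2\pi c_1(X)$ with
\[
(1-\ep)\om\le\Ric(\om)\le(1+\ep)\om .
\]
\item Some K\"ahler metric $\om$ on $X$, in any class, satisfies $(1-\ep_n)\om\le\Ric(\om)\le(1+\ep_n)\om$.
\item Some K\"ahler metric $\om\in2\pi c_1(X)$ satisfies $\Ric(\om)\le(1+\ep_n)\om$.
\end{enumerate}
\end{theo}

\begin{rem}
The main new implication is $(1)\Rightarrow(2)$. The implication $(3)\Rightarrow(1)$ is a short consequence of known results on stability thresholds.
\end{rem}

It follows that pinching does not force a K\"ahler-Einstein metric to exist, even if the complex structure is allowed to change.

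\begin{cor}\label{cor1}
There is a closed simply connected smooth $6$-manifold which carries, for every $\ep>0$, a K\"ahler metric with $(1-\ep)\om\le\Ric(\om)\le(1+\ep)\om$, but which carries no K\"ahler-Einstein metric for any complex structure.
\end{cor}

\begin{rem}
The manifold is the blow-up of the quintic del Pezzo threefold along a line. We make no claim about non-K\"ahler Einstein metrics on it.
\end{rem}

\subsection{Two-sided bounds on general Fano manifolds}

For $0<t<R(X)$ we write
\begin{equation}\label{theta}
\theta=\theta(X,t)=\frac{R(X)-t}{1-t}\in(0,1].
\end{equation}
Thus $\theta=1$ for all $t$ when $X$ is K-semistable. Theorem \ref{main1} rests on the following existence result.

\begin{theo}\label{main2}
Given $n$ and $t_0>0$, there is a constant $C=C(n,t_0)$ with the following property. If $X$ is a Fano manifold of dimension $n$ and $t_0\le t<R(X)$, then there is a K\"ahler metric $\om\in2\pi c_1(X)$ with
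\[
t\om<\Ric(\om)\le\big(t+(1-t)e^{C/\theta}\big)\om .
\]
\end{theo}

In the other direction, upper bounds are obstructed.

\begin{theo}\label{main3}
Let $X$ be a Fano manifold of dimension $n$ and $\om\in2\pi c_1(X)$ a K\"ahler metric.
\begin{enumerate}
\item If $\Ric(\om)\le\Lambda\om$, then $R(X)\ge1-n(\Lambda-1)$.
\item If $0<t<1$ and $t\om<\Ric(\om)\le(t+(1-t)K)\om$, then $K\ge\theta^{-1/n}$.
\end{enumerate}
\end{theo}

Define the least upper bound of the Ricci curvature by
\[
R^+(X)=\inf\{\Lambda:\ \Ric(\om)\le\Lambda\om\ \text{ for some K\"ahler metric }\om\in2\pi c_1(X)\}.
\]

\begin{cor}\label{cor2}
There are constants $c_n,C_n>0$ such that every Fano manifold $X$ of dimension $n$ carries a K\"ahler metric $\om\in2\pi c_1(X)$ with $c_n\om\le\Ric(\om)\le C_n\om$. Moreover,
\[
\frac1n\,(1-R(X))\le R^+(X)-1\le C_n\,(1-R(X)).
\]
\end{cor}

\begin{rem}
By Theorem \ref{main3}(2), on a K-unstable manifold the upper bound must blow up as $t\to R(X)$. So some dependence on $\theta$ is necessary in Theorem \ref{main2}. We do not know its true order, nor the exact value of $R^+(X)$ for K-unstable $X$. Our constants are not effective.
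\end{rem}

\subsection{Main ideas of the proof of Theorem \ref{main2}}

We solve
\begin{equation}\label{tKE}
\Ric(\om)=t\om+(1-t)\eta
\end{equation}
and treat $\eta$ as a second unknown, which ranges over the Fubini-Study metrics of one pluri-anticanonical system. The aim is to arrange $\eta\le C\om$.

\medskip
{\bf STEP 1:} We minimize a twisted Ding functional jointly in $\om$ and $\eta$, after subtracting a small multiple of the logarithm of the determinant of the Hermitian form defining $\eta$. The margin $R(X)-t$ makes this problem proper. At the minimum, every section carries a definite share of the volume $\om^n$.

\medskip
{\bf STEP 2:} Since $\Ric(\om)>t\om$, this property forces the Hermitian form to be comparable to a multiple of the $L^2$ inner product of $\om$. The partial $C^0$ estimate of Liu-Sz\'ekelyhidi \cite{LS} and the gradient estimate for holomorphic sections then give $\eta\le C\om$.

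\medskip
Balancing an embedding against a measure goes back to Bourguignon-Li-Yau \cite{BLY}, and its variational form with a logarithmic determinant appears in Donaldson \cite{Do09}. Related finite-dimensional Ding functionals are studied in \cite{BBGZ,RTZ}. We need only an inequality in place of the balancing equation. This is why the argument works at a fixed level and without polystability. The proof of Theorem \ref{main3} adapts the convexity method behind the lower bounds for the Calabi energy in \cite{Do05,Ch09}.

\subsection{The organization}

Section 2 fixes notation and states the results that we quote. Section 3 contains the proof of Theorem \ref{main3}, and Section 4 the estimates for STEP 2. Theorem \ref{main2} is proved in Section 5. Theorem \ref{main1} and the two corollaries are proved in Section 6.

\section{Setup and known results}

\subsection{Setup of notations}

Let $X$ be a Fano manifold of dimension $n$. For a K\"ahler metric $\om$ we write $\Delta=\tr_\om\ddb$ and $\Sc(\om)=\tr_\om\Ric(\om)$. Fix a K\"ahler metric $\om_0\in2\pi c_1(X)$, and put
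\[
V=\int_X\om_0^n,\qquad \cH=\{\phi\in C^\infty(X,\mathbb R):\ \om_\phi=\om_0+\ddb\phi>0\},\qquad \mu_\phi=\frac{\om_\phi^n}{V}.
\]
Let $\nu$ be the smooth volume form of mass one whose Ricci form is $\om_0$.

\subsection{Energy functionals and geodesics}

For $\phi\in\cH$ define
\[
E(\phi)=\frac1{(n+1)V}\sum_{j=0}^n\int_X\phi\,\om_\phi^j\wedge\om_0^{n-j},\qquad
L(\phi)=-\log\int_Xe^{-\phi}d\nu ,
\]
\[
M(\phi)=\int_X\log\frac{\mu_\phi}{e^{-\phi}\nu}\,d\mu_\phi-E(\phi).
\]
The functional $E$ is concave along affine segments, and $M$ is the $K$-energy up to an additive constant. Jensen's inequality gives
\begin{equation}\label{MD}
M\ge L-E .
\end{equation}

Any $\phi,\chi\in\cH$ are joined by a weak geodesic $(\phi_s)_{0\le s\le1}$ which is $C^1$ on $[0,1]\times X$ \cite{Ch00}. Its initial velocity satisfies
\begin{equation}\label{geo}
\int_X\dot\phi_0\,d\mu_\phi=E(\chi)-E(\phi),\qquad \dot\phi_0\ge\inf_X(\chi-\phi).
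\end{equation}
The first relation holds because $E$ is affine along $\phi_s$. The second holds because $\phi+s\inf_X(\chi-\phi)$ is a subgeodesic lying below $\phi_s$.

\begin{theo}\label{convex}
\begin{enumerate}
\item {\rm(Berndtsson \cite{Be})} If $\phi_s,\psi_s$ are weak geodesics, possibly constant, and $0\le t\le1$, then $L(t\phi_s+(1-t)\psi_s)$ is convex in $s$.
\item {\rm(Berman-Berndtsson \cite{BB})} For the weak geodesic from $\phi$ to $\chi$,
\[
M(\chi)-M(\phi)\ge-\int_X\dot\phi_0\,(\Sc(\om_\phi)-n)\,d\mu_\phi .
\]
\end{enumerate}
\end{theo}

\subsection{Twisted K\"ahler-Einstein metrics}

For $0<t<1$ and $\phi,\psi\in\cH$, put
\[
D_t(\phi,\psi)=L(t\phi+(1-t)\psi)-tE(\phi).
\]
The pair $\om=\om_\phi$, $\eta=\om_\psi$ solves (\ref{tKE}) exactly when
\begin{equation}\label{MA}
\mu_\phi=\frac{e^{-t\phi-(1-t)\psi}\,\nu}{\int_Xe^{-t\phi-(1-t)\psi}\,d\nu}.
\end{equation}

\begin{theo}\label{exist}
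If $0<t<R(X)$ and $\psi\in\cH$, then (\ref{MA}) has a solution $\phi\in\cH$, and this solution minimizes $D_t(\cdot,\psi)$ on $\cH$.
\end{theo}

Existence is due to Sz\'ekelyhidi \cite{Sz}. Minimality follows from Theorem \ref{convex}(1): along a geodesic starting at $\phi$, the function $D_t(\phi_s,\psi)$ is convex, and its initial derivative vanishes by (\ref{geo}) and (\ref{MA}).

Taking $\psi=0$ gives a Moser-Trudinger inequality. For each $0<a<R(X)$ there is a constant $C_a$ with
\begin{equation}\label{MT}
L(a\chi)\ge aE(\chi)-C_a\qquad\text{for all }\chi\in\cH .
\end{equation}

\subsection{The stability threshold}

For an ample $\mathbb Q$-divisor $H$ and a prime divisor $F$ over $X$, let $A(F)$ be the log discrepancy, and put
\[
S_H(F)=\frac1{H^n}\int_0^\infty\vol(H-xF)\,dx,\qquad \delta(H)=\inf_F\frac{A(F)}{S_H(F)} .
\]
We abbreviate $S=S_{-K_X}$ and $\delta(X)=\delta(-K_X)$.

\begin{theo}\label{delta}
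\begin{enumerate}
\item {\rm(\cite{BBJ,CRZ,Li})} $R(X)=\min\{\delta(X),1\}$, and $R(X)=1$ if and only if $X$ is K-semistable.
\item {\rm(\cite{BBJ})} If $\om\in2\pi c_1(H)$ is K\"ahler and $\Ric(\om)>t\om$ with $t>0$, then $\delta(H)\ge t$.
\item {\rm(\cite{KMM,BLX})} On Fano manifolds of a given dimension, $R(X)$ takes only finitely many values, all positive.
\item {\rm(\cite{LXZ})} If $\delta(X)<1$, then $\delta(X)=A(F)/S(F)$ for a prime divisor $F$ over $X$ whose filtration of the anticanonical ring is finitely generated.
\end{enumerate}
\end{theo}

Statement (3) combines the boundedness of Fano manifolds with the constructibility of $\min\{\delta,1\}$ in families.

Let $F$ be as in (4), and let $m$ be sufficiently divisible. Choose a basis $e_i$ of $H^0(X,K_X^{-m})$ adapted to the filtration, and put $p_i=\mathrm{ord}_F(e_i)\ge0$. Using a Hermitian metric on $K_X^{-1}$ with curvature $\om_0$, define
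\begin{equation}\label{ray}
\chi_s=\frac1m\log\sum_ie^{sp_i}|e_i|^2\in\cH,\qquad s\ge0 .
\end{equation}
The filtration defines a normal ample test configuration with integral central fibre and Futaki invariant $A(F)-S(F)$ \cite{Fu}. The ray (\ref{ray}) comes from a smooth positive metric on this configuration. The slope formulas of \cite{BHJ} therefore give
\begin{equation}\label{slope}
\lim_{s\to\infty}\frac{E(\chi_s)}s=S(F),\qquad\lim_{s\to\infty}\frac{M(\chi_s)}s=A(F)-S(F).
\end{equation}

\subsection{The partial $C^0$ estimate}

The following theorem was conjectured by Tian. Donaldson-Sun \cite{DS} proved it under a two-sided Ricci bound. We need the version with a lower bound only.

\begin{theo}[Liu-Sz\'ekelyhidi \cite{LS}]\label{partial}
Given $n,d,v>0$, there are $k_0\in\mathbb N$ and $b>0$ with the following property. Let $(X,\om)$ be a compact K\"ahler $n$-fold with $\Ric(\om)>-\om$, diameter less than $d$ and volume greater than $v$. Let $H$ be a Hermitian holomorphic line bundle with curvature $\om$. Then for each $x\in X$ there is $\sigma\in H^0(X,H^{k_0})$ with $\|\sigma\|_{L^2}=1$ and $|\sigma(x)|>b$.
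\end{theo}

\section{Energy functionals and upper Ricci bounds}

In this section we prove Theorem \ref{main3}. Both parts reduce to the same criterion.

\begin{lem}\label{criterion}
Suppose that there are constants $c\ge0$ and $C$ such that
\begin{equation}\label{crit}
M(\chi)\ge-c\,\big(E(\chi)-\inf_X\chi\big)-C\qquad\text{for all }\chi\in\cH .
\end{equation}
Then $R(X)\ge1-c$.
\end{lem}

\begin{proof}
We may assume $R(X)<1$. Take $F$ as in Theorem \ref{delta}(4) and $\chi_s$ as in (\ref{ray}). Since $p_i\ge0$, we have $\chi_s\ge\chi_0$, so $\inf_X\chi_s$ is bounded below. Apply (\ref{crit}) to $\chi_s$, divide by $s$, and use (\ref{slope}). This gives $A(F)-S(F)\ge-cS(F)$, that is, $\delta(X)\ge1-c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Write $\om=\om_\phi$. In this proof $C$ denotes constants independent of $\chi\in\cH$.

(1) Put $c=n(\Lambda-1)$. Then $\Sc(\om)-n\le c$. Since $\Sc(\om)-n$ has mean zero, $c\ge0$. Let $\phi_s$ be the geodesic from $\phi$ to $\chi$, and put $w=\dot\phi_0-\inf_X(\chi-\phi)\ge0$. By Theorem \ref{convex}(2) and (\ref{geo}),
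\begin{align*}
M(\chi)-M(\phi)&\ge-\int_Xw\,(\Sc(\om)-n)\,d\mu_\phi\ \ge\ -c\int_Xw\,d\mu_\phi\\
&=-c\,\big(E(\chi)-E(\phi)-\inf_X(\chi-\phi)\big).
\end{align*}
Hence (\ref{crit}) holds, and Lemma \ref{criterion} applies.

(2) Define $\eta=\om_\psi$ by (\ref{tKE}). It is a K\"ahler form in $2\pi c_1(X)$ with $\eta\le K\om$. Thus $K\ge1$ and $\mu_\phi\ge K^{-n}\mu_\psi$. Let $\phi_s$ and $\psi_s$ be the geodesics from $\phi$ and from $\psi$ to the same endpoint $\chi$. By Theorem \ref{convex}(1) and (\ref{MA}),
\[
L(\chi)\ge L(t\phi+(1-t)\psi)+t\int_X\dot\phi_0\,d\mu_\phi+(1-t)\int_X\dot\psi_0\,d\mu_\phi .
\]
The first integral equals $E(\chi)-E(\phi)$. With $q=\inf_X(\chi-\psi)$ we have $\dot\psi_0-q\ge0$, so
\[
\int_X\dot\psi_0\,d\mu_\phi\ge q+K^{-n}\int_X(\dot\psi_0-q)\,d\mu_\psi
\ge K^{-n}E(\chi)+(1-K^{-n})\inf_X\chi-C .
\]
Together with (\ref{MD}), this gives (\ref{crit}) with $c=(1-t)(1-K^{-n})$. Lemma \ref{criterion} yields $R(X)\ge t+(1-t)K^{-n}$, which says $\theta\ge K^{-n}$.
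\end{proof}

\section{Some technical lemmas}

Fix $n$ and $t_0>0$. Throughout this section, $X$ is a Fano $n$-fold and $\om\in2\pi c_1(X)$ is a K\"ahler metric with
\begin{equation}\label{lower}
\Ric(\om)\ge t_0\om .
\end{equation}
We equip $K_X^{-1}$ with a Hermitian metric of curvature $\om$, and take $L^2$ norms with respect to $\mu=\om^n/V$.

\subsection{Estimates of holomorphic sections}

The next lemma collects standard estimates (cf.\ \cite{Ti90,DS}) and fixes the integer $k$ used in the rest of the paper.

\begin{lem}\label{sections}
There are $k\in\mathbb N$ and $C_1,C_2\ge1$, depending only on $n$ and $t_0$, such that $K_X^{-k}$ is very ample and the following hold.
\begin{enumerate}
\item Every $\sigma\in H^0(X,K_X^{-k})$ with $\|\sigma\|_{L^2}=1$ satisfies
\[
|\sigma|^2\le C_1,\qquad|\nabla\sigma|^2\le C_1,\qquad\int_X\log\frac{C_1}{|\sigma|^2}\,d\mu\le C_2 .
\]
\item If $\sigma_1,\dots,\sigma_N$ is an orthonormal basis of $H^0(X,K_X^{-k})$, then
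\[
\sum_i|\sigma_i|^2\ge C_1^{-1},\qquad N\le C_1 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{lower}) and the theorems of Myers and Bishop, the diameter and the volume are bounded above. The volume is bounded below because $c_1(X)^n$ is a positive integer. Hence the Sobolev constant is uniformly bounded, and the Green function is uniformly bounded below (cf.\ \cite{BM}).

For a holomorphic section $\sigma$ of $K_X^{-j}$, the Bochner formulas read
\begin{align*}
\Delta|\sigma|^2&=|\nabla\sigma|^2-nj|\sigma|^2,\\
\Delta|\nabla\sigma|^2&=|\nabla\nabla\sigma|^2+nj^2|\sigma|^2-(n+2)j|\nabla\sigma|^2+\Ric(\nabla\sigma,\nabla\sigma),
\end{align*}
where $\nabla$ is the $(1,0)$ covariant derivative. The first gives $\|\nabla\sigma\|^2_{L^2}=nj\|\sigma\|_{L^2}^2$. The Ricci term in the second is nonnegative. Moser iteration therefore gives
\begin{equation}\label{moser}
\sup_X\big(|\sigma|^2+|\nabla\sigma|^2\big)\le C(n,t_0,j)\,\|\sigma\|^2_{L^2}.
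\end{equation}

By boundedness \cite{KMM}, there is $k_1=k_1(n)$ such that $K_X^{-k_1}$ is very ample. Let $k_0$ be given by Theorem \ref{partial}, and put $k=k_0k_1$. Given $x\in X$, take the $k_1$-th power of the section provided by Theorem \ref{partial}. Its value at $x$ is bounded below, and its $L^2$ norm is bounded above by (\ref{moser}). The sum $\sum_i|\sigma_i(x)|^2$ is the maximum of $|\sigma(x)|^2$ over sections of unit norm. So it lies between $C_1^{-1}$ and $C_1$ for a suitable $C_1$, and integration gives $N\le C_1$.

Finally, let $\|\sigma\|_{L^2}=1$ and $u=\log(|\sigma|^2+\ep)$. Then $\Delta u\ge-nk$ and $\sup_Xu\ge0$. Green's formula gives $\int_Xu\,d\mu\ge-C(n,t_0)$. Letting $\ep\to0$ proves the integral bound.
\end{proof}

\subsection{Estimate of the Fubini-Study metric}

A basis $s_1,\dots,s_N$ of $H^0(X,K_X^{-k})$ determines a K\"ahler form
\begin{equation}\label{FS}
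\eta=\om+\frac1k\ddb\log\sum_i|s_i|^2\in2\pi c_1(X).
\end{equation}
It is $1/k$ times the pull-back of the Fubini-Study form, so it does not depend on $\om$.

\begin{lem}\label{schwarz}
Let $0<\beta\le1$. Suppose that for every unit vector $a\in\mathbb C^N$,
\begin{equation}\label{share}
\int_X\frac{|\sum_ia_is_i|^2}{\sum_i|s_i|^2}\,d\mu\ge\beta .
\end{equation}
Then $\eta\le e^{C_3/\beta}\om$, where $C_3$ depends only on $n$ and $t_0$.
\end{lem}

\begin{proof}
Neither $\eta$ nor the hypothesis is affected by a unitary change of the basis, or by multiplying all the $s_i$ by one nonzero constant. We may therefore assume that
\[
s_i=b_i\sigma_i,\qquad 1=b_1\ge b_2\ge\dots\ge b_N>0,
\]
with $\sigma_1,\dots,\sigma_N$ orthonormal in $L^2$. Put
\[
Q=\sum_i|s_i|^2,\qquad\ell=-\log b_N^2\ge0,\qquad f=\log\frac{C_1}{|\sigma_1|^2}\ge0 .
\]
Since $Q\ge|\sigma_1|^2$ and $|s_N|^2\le C_1e^{-\ell}$, we have
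\[
\frac{|s_N|^2}Q\le\min\{1,e^{f-\ell}\}\le\frac{1+f}{1+\ell}.
\]
The last inequality is clear if $f\ge\ell$. If $f<\ell$, it follows from $e^{f-\ell}\le(1+\ell-f)^{-1}$ and $(1+f)(1+\ell-f)\ge1+\ell$. Integrating, and using (\ref{share}) and Lemma \ref{sections}(1), we obtain
\begin{equation}\label{ell}
1+\ell\le\frac{1+C_2}\beta .
\end{equation}

By Lemma \ref{sections}(2), $Q\ge e^{-\ell}C_1^{-1}$ everywhere. Also $\Delta Q=\sum_i|\nabla s_i|^2-nkQ$. Taking the trace of (\ref{FS}) gives
\[
k\,\tr_\om\eta=nk+\Delta\log Q\le nk+\frac{\Delta Q}{Q}=\frac{\sum_i|\nabla s_i|^2}{Q}\le NC_1^2e^\ell\le C_1^3e^\ell .
\]
Since $\eta>0$ and $\beta\le1$, the lemma follows from (\ref{ell}).
\end{proof}

\section{Proof of Theorem \ref{main2}}

It remains to solve (\ref{tKE}) with a twisting form that satisfies (\ref{share}).

\begin{prop}\label{balance}
Let $K_X^{-k}$ be very ample, let $N=h^0(X,K_X^{-k})$, and let $0<t<R(X)$. There are a K\"ahler metric $\om\in2\pi c_1(X)$ and a basis $s_1,\dots,s_N$ of $H^0(X,K_X^{-k})$ such that (\ref{tKE}) holds with the form $\eta$ of (\ref{FS}), and (\ref{share}) holds with
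\[
\beta=\frac{\theta}{4(n+1)N}.
\]
\end{prop}

\begin{proof}
The constants $C$ in this proof may depend on $X$, $k$ and $t$. They serve only to produce a minimizer, and do not enter $\beta$.

Fix a basis $e_1,\dots,e_N$ of $H^0(X,K_X^{-k})$. Give $K_X^{-1}$ the Hermitian metric for which $\sum_i|e_i|^2=1$, and take its curvature as the reference metric $\om_0$. For a Hermitian matrix $P\ge I$, put
\[
Q_P=\sum_{i,j}P_{ij}\langle e_i,e_j\rangle,\qquad\psi_P=\frac1k\log Q_P\in\cH .
\]
The function $Q_P$ is nondecreasing in $P$, so $\psi_P\ge0$. Let $\lambda(P)$ be the largest eigenvalue of $P$, and define
\[
\mathcal F(P)=\inf_{\phi\in\cH}D_t(\phi,\psi_P),\qquad\tau=\frac{R(X)-t}2 .
\]

\medskip
{\bf STEP 1.} (A lower bound for $\mathcal F$.)
We claim that
\begin{equation}\label{Flower}
\mathcal F(P)\ge\frac{\tau}{(n+1)k}\log\lambda(P)-C\qquad\text{for all }P\ge I .
\end{equation}
Put $a=t+\tau<R(X)$. For $\phi\in\cH$, the convex combination $\chi=(t\phi+\tau\psi_P)/a$ lies in $\cH$. Since $\psi_P\ge0$ and $\tau\le1-t$, we have $t\phi+(1-t)\psi_P\ge a\chi$. The monotonicity of $L$, inequality (\ref{MT}) and the concavity of $E$ give
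\[
L(t\phi+(1-t)\psi_P)\ge L(a\chi)\ge aE(\chi)-C\ge tE(\phi)+\tau E(\psi_P)-C .
\]
Hence $\mathcal F(P)\ge\tau E(\psi_P)-C$.

Because $\psi_P\ge0$, every term in the definition of $E(\psi_P)$ is nonnegative. Keeping only the term $j=0$, we get
\[
E(\psi_P)\ge\frac1{n+1}\int_X\psi_P\,d\mu_0 .
\]
Let $v$ be a unit eigenvector for $\lambda(P)$, and put $e=\sum_iv_ie_i$. Then $Q_P\ge\lambda(P)|e|^2$. By compactness of the unit sphere, $\sup_X|e|^2\ge C^{-1}$. Since $\frac1k\log|e|^2$ is $\om_0$-plurisubharmonic, it follows that $\int_X\log|e|^2\,d\mu_0\ge-C$. This proves (\ref{Flower}).

\medskip
{\bf STEP 2.} (Existence of a minimizer.)
Define
\[
\mathcal G(P)=\mathcal F(P)-\kappa\log\det P,\qquad\kappa=\frac{\tau}{2(n+1)kN}.
\]
This function is continuous, because $|\mathcal F(P)-\mathcal F(P')|\le\sup_X|\psi_P-\psi_{P'}|$. From $\det P\le\lambda(P)^N$ and (\ref{Flower}),
\[
\mathcal G(P)\ge\frac{\tau}{2(n+1)k}\log\lambda(P)-C .
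\]
So $\mathcal G$ attains its minimum on the closed set $\{P\ge I\}$. From now on $P$ denotes a minimizer.

By Theorem \ref{exist} there is $\phi\in\cH$ which solves (\ref{MA}) with $\psi=\psi_P$ and satisfies $D_t(\phi,\psi_P)=\mathcal F(P)$. Put $\om=\om_\phi$ and $\eta=\om_{\psi_P}$. Write $P=BB^*$ and set $s_j=\sum_iB_{ij}e_i$. Then $Q_P=\sum_j|s_j|^2$. Thus $\eta$ is the form (\ref{FS}) attached to this basis, and (\ref{tKE}) holds.

\medskip
{\bf STEP 3.} (The first variation.)
Let $u\in\mathbb C^N$ be a unit vector and $s=\sum_ju_js_j$. For $\ep\ge0$ put $P_\ep=B(I+\ep uu^*)B^*$. Then
\[
P_\ep\ge P\ge I,\qquad Q_{P_\ep}=Q_P+\ep|s|^2,\qquad\det P_\ep=(1+\ep)\det P .
\]
By definition, $\mathcal F(P_\ep)\le D_t(\phi,\psi_{P_\ep})$. The minimality of $P$ therefore gives
\[
0\le\mathcal G(P_\ep)-\mathcal G(P)\le D_t(\phi,\psi_{P_\ep})-D_t(\phi,\psi_P)-\kappa\log(1+\ep).
\]
The right side is smooth in $\ep$ and vanishes at $\ep=0$, so its derivative there is nonnegative. Using (\ref{MA}) to compute this derivative, we find
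\[
\frac{1-t}k\int_X\frac{|s|^2}{Q_P}\,d\mu_\phi\ge\kappa .
\]
The ratio $|s|^2/Q_P$ does not depend on the Hermitian metric on $K_X^{-1}$. Finally,
\[
\frac{k\kappa}{1-t}=\frac{R(X)-t}{4(n+1)N(1-t)}=\beta ,
\]
which proves (\ref{share}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $k=k(n,t_0)$ be the integer of Lemma \ref{sections}, and apply Proposition \ref{balance}. The resulting metric satisfies
\[
\Ric(\om)=t\om+(1-t)\eta>t\om\ge t_0\om ,
\]
so the results of Section 4 apply to it. In particular $N\le C_1$, and (\ref{share}) holds with $\beta=\theta/(4(n+1)C_1)$. Lemma \ref{schwarz} gives $\eta\le e^{C/\theta}\om$ with $C=4(n+1)C_1C_3$.
\end{proof}

\section{Proof of Theorem \ref{main1} and the corollaries}

By Theorem \ref{delta}(3), there are $r_n,\gamma_n\in(0,1)$ such that every Fano $n$-fold satisfies
\begin{equation}\label{gap}
R(X)\ge r_n,\qquad\text{and}\qquad R(X)>1-\gamma_n\ \Longrightarrow\ R(X)=1 .
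\end{equation}

\subsection{The pinching theorem}

\begin{proof}[Proof of Theorem \ref{main1}]
Choose $0<\ep_n<1/2$ so small that
\[
n\ep_n<\gamma_n,\qquad\Big(\frac{1-2\ep_n}{1+2\ep_n}\Big)^{n+1}>1-\gamma_n .
\]

Assume (1). Then $R(X)=1$ and $\theta=1$. For every $t\in[1/2,1)$, Theorem \ref{main2} gives a metric with
\[
t\om<\Ric(\om)\le\big(1+(1-t)e^{C(n,1/2)}\big)\om .
\]
Letting $t\to1$ proves (2). Clearly (2) implies (3) and (4).

Assume (4). The class $c_1(X)$ contains a K\"ahler form, so $X$ is Fano. Theorem \ref{main3}(1) gives $R(X)\ge1-n\ep_n$, and (1) follows from (\ref{gap}).

Assume (3). Again $X$ is Fano, so $H^2(X,\mathbb R)=H^{1,1}(X,\mathbb R)$. After adding a small closed $(1,1)$-form to $\om$, we may assume that $\om\in2\pi c_1(H)$ for an ample $\mathbb Q$-divisor $H$, and that
\[
(1-2\ep_n)\om<\Ric(\om)<(1+2\ep_n)\om .
\]
Then $(1+2\ep_n)H+K_X$ and $-K_X-(1-2\ep_n)H$ are ample. By monotonicity and homogeneity of the volume, every prime divisor $F$ over $X$ satisfies
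\[
(-K_X)^nS(F)\le(1+2\ep_n)^{n+1}H^nS_H(F)\le\frac{(1+2\ep_n)^{n+1}}{(1-2\ep_n)^n}(-K_X)^nS_H(F).
\]
Theorem \ref{delta}(2) gives $A(F)\ge(1-2\ep_n)S_H(F)$. Hence $\delta(X)>1-\gamma_n$, and (1) follows from (\ref{gap}).
\end{proof}

\subsection{Uniform bounds}

\begin{proof}[Proof of Corollary \ref{cor2}]
The lower bound for $R^+(X)-1$ is Theorem \ref{main3}(1).

If $R(X)=1$, then $R^+(X)=1$ by Theorem \ref{main1}, and Theorem \ref{main2} with $t=1/2$ gives the required metric.

If $R=R(X)<1$, take $t=R^2\ge r_n^2$. Then
\[
\theta=\frac R{1+R}\ge\frac{r_n}2,\qquad1-t\le2(1-R).
\]
Theorem \ref{main2} gives a metric with $r_n^2\,\om\le\Ric(\om)\le\big(1+C(n)(1-R)\big)\om$. This proves both assertions.
\end{proof}

\subsection{A pinched manifold without K\"ahler-Einstein structures}

\begin{proof}[Proof of Corollary \ref{cor1}]
Family 2.26 in the Mori-Mukai classification \cite{MM} consists of the blow-ups of the quintic del Pezzo threefold $V_5$ along a line. By \cite{ACC}, its general member $X$ is K-semistable, and no smooth member is K-polystable. Hence no smooth member is K\"ahler-Einstein \cite{Ber}. Let $Z$ be the smooth manifold underlying $X$. It is simply connected, with $b_2=2$ and $b_3=0$. It carries the required pinched metrics by Theorem \ref{main1}.

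Suppose that some complex structure on $Z$ is K\"ahler-Einstein, and call the resulting threefold $Y$. The Betti numbers force $h^{0,1}=h^{0,2}=h^{0,3}=0$, so $c_1c_2(Y)=24\chi(\mathcal O_Y)=24$. In particular, the Einstein constant is not zero. If it were negative, the Miyaoka-Yau inequality \cite{Ya} would give $-c_1c_2\ge\frac38(-c_1)^3>0$, which is false. So $Y$ is a Fano threefold with $b_2=2$ and $b_3=0$.

To identify its family, take a basis $x,y$ of $H^2(Y,\mathbb Z)$ and put $(a,b,c,d)=(x^3,x^2y,xy^2,y^3)$. The discriminant
\[
\mathcal D=a^2d^2-3b^2c^2+4ac^3+4b^3d-6abcd
\]
is independent of the basis and of the orientation. It is therefore a diffeomorphism invariant.

By \cite{MM}, there are fourteen families with $b_2=2$ and $b_3=0$. Nine of them are blow-ups of $\PP^3$, the quadric $Q$ or $V_5$ along a smooth rational curve of degree $e$. If the threefold being blown up has degree $a$ and index $r$, then $(a,b,c,d)=(a,0,-e,2-re)$. Here $(a,r)=(1,4)$, $(2,3)$ and $(5,2)$ respectively. This gives the following values.
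\[
\begin{array}{c|ccccccccc}
\text{family}&2.20&2.21&2.22&2.26&2.27&2.29&2.30&2.31&2.33\\\hline
\text{base}&V_5&Q&V_5&V_5&\PP^3&Q&\PP^3&Q&\PP^3\\
e&3&4&2&1&3&2&2&1&1\\
\mathcal D&-140&-112&-60&-20&-8&0&4&-4&0
\end{array}
\]
The other five families are the divisors of bidegree $(1,2)$ and $(1,1)$ in $\PP^2\times\PP^2$, the product $\PP^1\times\PP^2$, the blow-up of $\PP^3$ at a point, and $\PP(\mathcal O\oplus\mathcal O(2))$ over $\PP^2$. For these, $(a,b,c,d)$ equals
\[
(0,2,1,0),\quad(0,1,1,0),\quad(0,0,1,0),\quad(1,0,0,1),\quad(0,1,2,4),
\]
and $\mathcal D=-12,\,-3,\,0,\,1,\,4$ respectively.

Thus $\mathcal D=-20$ occurs only in family 2.26. So $Y$ belongs to that family, which has no K\"ahler-Einstein member. This contradiction proves the corollary.
\end{proof}

\end{document}
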